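\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{alphtheo}{Theorem}
\renewcommand{\thealphtheo}{\Alph{alphtheo}}
\theoremstyle{definition}
\newtheorem*{conj}{Conjecture}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{exem}[theo]{Example}
\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\Z{\mathbb{Z}}\def\A{\mathbb{A}}
\def\O{\mathcal{O}}\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}
\def\cX{\mathcal{X}}\def\cZ{\mathcal{Z}}\def\cC{\mathcal{C}}\def\cU{\mathcal{U}}
\def\cJ{\mathcal{J}}\def\cT{\mathcal{T}}\def\cG{\mathcal{G}}\def\cE{\mathcal{E}}
\def\pf{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Arithmetic 2-jets and the four-term unit equation}
\author{Claude}
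\date{Autonomous unpublished manuscript}

\begin{abstract}
Brownawell--Masser and Voloch proved that a nondegenerate solution of $u_1+u_2+u_3+u_4=0$ in $S$-units of a complex function field of genus $g$ has height at most $3(2g-2+|S|)$. We lower the constant $3$ to $8/3$, apart from solutions lying on finitely many plane curves which depend neither on the field nor on $S$. More generally, we bound the canonical degree of all but finitely many curves by $8/3$ times their logarithmic canonical degree $2g-2+|S|$, on every canonically polarized log surface with $c_1^2\geq c_2$. The constant predicted by Vojta's conjecture is $2+\varepsilon$, which we do not reach. The proof uses jet differentials that involve the geometric and the $p$-adic derivatives of a curve simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Canonical degrees of curves}
Let $X$ be a smooth complex projective surface and let $D$ be a reduced divisor with simple normal crossings, possibly empty. We write
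\[
K=K_X+D,\qquad \Omega=\Omega^1_X(\log D),\qquad c_1^2=K^2,\qquad c_2=c_2(\Omega).
\]
For an integral curve $C\not\subset D$, let $g$ be the genus of its normalization, let $S$ be the set of points of the normalization over $D$, and put
\[
\chi(C)=2g-2+|S|.
\]
Vojta's conjectures \cite{Voj} predict a linear bound for $K\cdot C$ in terms of $\chi(C)$. Autissier, Chambert-Loir and Gasbarri \cite{ACG} showed by means of Shimura curves that its slope cannot in general be less than $2$. This leads to the following statement (see \cite{CR} for $D=0$).

\begin{conj}
If $K$ is ample and $\varepsilon>0$, then $K\cdot C\leq(2+\varepsilon)\chi(C)$ for all but finitely many curves $C$.
\end{conj}

The simplest instance is the complement of four general lines in $\P^2$, for which $c_1^2=c_2=1$. Curves on this surface are solutions of the unit equation
\begin{equation}\label{eq:unit}
u_1+u_2+u_3+u_4=0.
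\end{equation}
The Wronskian method of Brownawell--Masser \cite{BM} and Voloch \cite{Vol} gives the slope $3$ when no subsum vanishes. This slope is attained, by the identity $x^3+y^3+z^3-3xyz=0$ on the line $x+y+z=0$ (see \cite{BB}). Any improvement must therefore allow exceptional curves.

Better estimates are known in restricted ranges. Corvaja and Zannier \cite{CZ} obtained sharp results on sums of units whose height is large with respect to the Euler characteristic. Guo, Hou and Xie \cite[Theorem 1.3]{GHX2} recently proved the conjecture, even with slope $1+\varepsilon$, for curves of genus at most one. To our knowledge, no slope below $3$ was known for \eqref{eq:unit} with unrestricted genus.

For $D=0$ and $c_1^2>c_2$, a linear bound is due to Bogomolov \cite{Bog}. Miyaoka \cite{Miy} obtained the explicit slope
\[
\frac{2c_1^2+\sqrt{2c_1^2(3c_2-c_1^2)}}{2(c_1^2-c_2)}.
\]
It exceeds $8/3$ as soon as $c_2>\frac{59}{128}c_1^2$, and tends to infinity as $c_2/c_1^2$ tends to $1$.

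\subsection{Main results}

\begin{alphtheo}\label{theo:A}
There is an absolute constant $\delta>0$ with the following property. If $K$ is ample and $c_2\leq(1+\delta)c_1^2$, then all but finitely many integral curves $C\not\subset D$ satisfy
\[
K\cdot C\leq\tfrac83\,\chi(C).
\]
\end{alphtheo}

The hypothesis holds for every smooth surface of sufficiently large degree $d$ in $\P^3$, since $c_2/c_1^2=(d^2-4d+6)/(d-4)^2$. On such a surface, $g-1\geq\frac{3}{16}(d-4)\deg C$ with finitely many exceptions. For the unit equation we obtain the following.

\begin{alphtheo}\label{theo:B}
There is a nonzero homogeneous polynomial $F\in\C[T_1,T_2,T_3]$ with the following property. Let $B$ be a smooth complex projective curve of genus $g$, let $S\subset B$ be finite, and let $u_1,\dots,u_4$ be $S$-units satisfying \eqref{eq:unit}, whose ratios are not all constant. If $F(u_1,u_2,u_3)\neq0$, then
\[
-\sum_{w\in B}\min_i\ord_w u_i\leq\tfrac83\,(2g-2+|S|).
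\]
\end{alphtheo}

In particular, only finitely many plane curves are extremal for the four-term inequality of Brownawell--Masser and Voloch. These results fall short of the conjecture: the best constant in Theorem~\ref{theo:B} lies between $2$ (Example~\ref{exem:hecke}) and $8/3$, and we do not determine it. Nor do we compute $F$.

\subsection{The arithmetic second fundamental form}
Spread out over the Witt vectors, $X$ becomes a threefold and $C$ a surface in it. This surface has a tangent plane and a second fundamental form. The latter has three coefficients. One is the usual Wronskian, and the other two involve derivatives with respect to $p$. We construct polynomials in these data by Riemann--Roch. They vanish to high order along any curve violating Theorem~\ref{theo:A}, and an elimination in the manner of Roth's lemma \cite{Roth} shows that there cannot be too many such curves.

Jet spaces in the direction of $p$ are due to Greenberg \cite{Gre} and Buium \cite{Bui}. The rank three cotangent bundle used below is that of Deligne--Illusie \cite{DI}; see also \cite{DKRZ}. The idea of using Witt jets to bound curves on varieties of general type comes from OpenAI's announced proof of Vojta's conjecture. We know that work only through the accounts in \cite{GHX1,GHX2}. We use none of its results, but Sections~\ref{se:vanishing} and~\ref{se:zero} may overlap with its techniques. Invariance under reparametrization, and the Riemann--Roch approach to $2$-jets, follow Demailly \cite{Dem} and Demailly--El Goul \cite{DEG}.

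\section{Arithmetic jet differentials}\label{se:jets}

Let $p$ be an odd prime, $\kappa=\overline{\mathbb F}_p$ and $W=W(\kappa)$. We write $[a]$ for a Teichm\"uller representative. In this section and the next, $(\cX,\mathcal D)$ is a smooth projective surface over $W$ with a relative simple normal crossing divisor. We denote its special fibre by $X_0$ and keep the notation $K$, $\Omega$ there. Functions on the perfection of an affine space are polynomials with exponents in $\Z[1/p]_{\geq0}$. On the perfection of a smooth variety, functions extend across closed subsets of codimension two.

\subsection{The arithmetic cotangent bundle}
A \emph{chart} is an affine open set $\cU$ with \'etale coordinates $t_1,t_2$ such that $\mathcal D=\{t_1t_2=0\}$, each $t_i$ being a unit or an equation of one component. For a perfect $\kappa$-algebra $R$ and $z_0\in\cU(R)$, put
\[
B(z_0)=W(R)[\xi_1,\xi_2]/(p,\xi_1,\xi_2)^3,\qquad \m=(p,\xi_1,\xi_2).
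\]
By \'etaleness, $z_0$ lifts to a unique map of $W$-algebras $\O(\cU)\to B(z_0)$ with $t_i\mapsto[t_i(z_0)]e^{\xi_i}$. A coordinate of another chart is locally $\tilde t=\gamma t_1^at_2^b$ with $\gamma$ a unit, and we put
\[
\tilde\xi=a\xi_1+b\xi_2+\log\bigl(\gamma/[\gamma(z_0)]\bigr)\in\m .
\]
These substitutions identify the rings attached to different charts. The cocycle condition is checked at the generic point, where $\xi_i=\log(t_i/[t_i(z_0)])$.

The modules $V=\m/\m^2$ thus form a vector bundle on $X_0^{\pf}$, with local basis $p,\xi_1,\xi_2$. We have $\m^2=S^2V$ and an exact sequence
\begin{equation}\label{eq:V}
0\to\O\xrightarrow{\ p\ }V\to\Omega\to0 .
\end{equation}
In particular $\det V=K$.

\subsection{Jets and jet differentials}
Put $B_1(R)=W(R)[\tau]/(p,\tau)^3$ and $\n=(p,\tau)$. An element of $\m$ or $\n$ is uniquely a combination of monomials in the generators with Teichm\"uller coefficients. We call these coefficients its \emph{digits}. There are nine for $\m$ and five for $\n$. If $R$ is a non-archimedean valued field, the largest absolute value of the digits is a submultiplicative ultrametric norm on $W_3(R)$ and on $B_1(R)$, because the Witt polynomials are isobaric.

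An \emph{arithmetic jet} at $z_0$ is a map of $W(R)$-algebras $\phi\colon B(z_0)\to B_1(R)$ with $\phi(\m)\subset\n$. Such jets form a scheme $\cJ$, which is locally the perfection of $X_0\times\A^{10}$. Reduction modulo $p$ maps $\cJ$ to the bundle $J_2$ of logarithmic $2$-jets \cite{DL}, and is locally a coordinate projection. A \emph{reparametrization} is a $W(R)$-automorphism $\psi$ of $B_1(R)$ with $\psi(\tau)\in\n$. We write $\psi'$ for the digit of $\tau$ in $\psi(\tau)$.

\begin{defi}
Let $A\in\Z[1/p]$ and $L\in\operatorname{Pic}(X_0)[1/p]$. A \emph{differential of weight $A$ with values in $L$} is a section $P$ of $L$ on $\cJ$ such that $P(\psi\circ\phi)=\psi'^AP(\phi)$. Its \emph{degree} in a chart is its total degree in the ten digits of $\phi(\xi_1),\phi(\xi_2)$.
\end{defi}

The reparametrizations $\tau\mapsto[\lambda]\tau$ show that a nonzero differential has nonnegative weight.

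\subsection{Second fundamental forms}
Let $Y$ be the perfect bundle of lines in $V$, with tautological sequence $0\to\O(-1)\to V\to Q\to0$. Thus $\det Q=K\otimes\O(1)$. Let $\cT$ parametrize the principal ideals $(g)$ with $g\in\m$ nowhere zero modulo $\m^2$. If $\ell\in V$ is the class of $g$, the generators of $(g)$ of class $\ell$ are the elements of $g+\ell V$. Hence $\cT\to Y$ is a torsor under $S^2Q\otimes\O(1)$.

\begin{lemm}\label{lemm:T}
A nonzero section of $(\det Q)^A\otimes L$ on $\cT$ defines a nonzero differential of weight $A$ with values in $L$, of degree at most $2A$ in every chart.
\end{lemm}

\begin{proof}
Write $\phi(\xi_i)\equiv[a_i]\tau+[b_i]p$ modulo $\n^2$. Outside the codimension two locus $a_1=a_2=0$, the jet $\phi$ is surjective. Its kernel is then generated by an element $g$ of class
\[
\ell=(a_1b_2-a_2b_1)\,p+a_2\xi_1-a_1\xi_2 .
\]
Every geometric point of $\cT$ arises in this way. Moreover, $\phi$ identifies $Q$ with $\n/\n^2$, whose determinant has the basis $p\wedge\tau$. A reparametrization multiplies this basis by $\psi'$. The section therefore gives a nonzero function of weight $A$, which extends to all of $\cJ$.

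In a chart, the section is a homogeneous function of degree $A$ of the nine digits of $g$. It is regular outside $\ell=0$, hence is a polynomial. Measure rational functions of the digits of $\phi$ by the absolute value $2^{\deg}$. The Teichm\"uller lift $\tilde\ell$ of $\ell$ and its image $\phi(\tilde\ell)\in\n^2$ have norm at most $4$. One obtains $g$ by subtracting from $\tilde\ell$ the element $\phi(\tilde\ell)$, with $\tau$ replaced by $[a_1]^{-1}(\xi_1-[b_1]p)$. This last element has norm $1$. So the digits of $g$ have degree at most $2$.
\end{proof}

\section{Existence of arithmetic jet differentials}\label{se:existence}

\subsection{The numerical condition}
For real $J,b,\sigma$, and with $w=1-2j$, put
\[
I(J,b,\sigma)=\int_0^J\!\!\int_0^j r\,(w^2-r^2)\Bigl((2-3b-j)^2-\frac{3\sigma-1}{2}\,(w^2+3r^2)\Bigr)\,dr\,dj .
\]
Integrating first in $r$, we find
\[
I\bigl(\tfrac14,\tfrac38,1\bigr)=\int_0^{1/4}\Bigl(-\frac{15}{128}j^2+\frac{51}{32}j^3-\frac{1833}{256}j^4+\frac{207}{16}j^5-\frac{31}{4}j^6\Bigr)dj=\frac{59}{9175040}>0 .
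\]
By continuity we may fix, in this order, rational numbers $J<\frac14$, $\eta<\frac12$ and $b>\frac38$ close to these bounds, and $\delta>0$, such that
\begin{equation}\label{eq:choice}
\eta(1-3J)+J>b\qquad\text{and}\qquad I(J,b,1+\delta)>0 .
\end{equation}
Since $I$ decreases with $\sigma$, it is positive for all $\sigma\leq1+\delta$.

\subsection{Riemann--Roch}

\begin{prop}\label{prop:existence}
Assume that $K$ is ample on $X_0$ and that $\sigma=c_2/c_1^2\leq1+\delta$. Assume also that the $\mathbb Q$-twist $\Omega\langle-\eta K\rangle$ is ample on a general member $\Gamma$ of some very ample linear system. Then, for some $A>0$, there is a nonzero differential of weight $A$ with values in $K^{-bA}$ and of degree at most $2A$.
\end{prop}

\begin{proof}
The sequence \eqref{eq:V} is defined on a finite Frobenius cover of $X_0$. We replace $X_0$ by this cover and $\Omega,K$ by their pullbacks, which preserves the hypotheses. We may then regard $Y$ as a smooth fourfold. Likewise, $\cT$ is defined after pullback by a power $F$ of the Frobenius of $Y$, say the $q$-th power map.

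Let $A$ be large and divisible. Let $\cE$ be the sheaf on $Y$ of functions of degree at most $JA$ on the fibres of $\cT$, twisted by $F^*((\det Q)^A\otimes K^{-bA})$. By Lemma~\ref{lemm:T}, it suffices to find a nonzero section of $\cE$.

The dual of $S^2Q\otimes\O(1)$ is $S^2Q\otimes(\det Q)^{-3}\otimes K$. Furthermore, $S^k(S^2Q)$ has a filtration with quotients $S^{2i}Q\otimes(\det Q)^{k-i}$, for $0\leq i\leq k$ and $i\equiv k\pmod 2$. Writing $k=jA$ and $i=rA$, we see that $\cE$ has a filtration with quotients
\[
\cE_{j,r}=F^*\bigl(S^{2i}Q\otimes(\det Q)^{a}\otimes K^{(j-b)A}\bigr),\qquad a=(w-r)A,\quad 0\leq r\leq j\leq J .
\]

\emph{Vanishing in degrees at least two.} Use the resolution
\[
0\to S^{2i-1}V\otimes\O(-1)\to S^{2i}V\to S^{2i}Q\to0 .
\]
Since $a\geq A/4$, neither term of the induced resolution of $\cE_{j,r}$ has higher direct images on $X_0$. Thus $H^3$ and $H^4$ of $\cE_{j,r}$ vanish, and $H^2$ is a quotient of $H^2(X_0,E)$, where
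\[
E=F^*S^{2i}V\otimes S^{qa}(\textstyle\bigwedge^2V)\otimes K^{q(j-b)A}.
\]
By \eqref{eq:V}, both $V$ and $(\bigwedge^2V)\langle-\eta K\rangle$ are nef on $\Gamma$. By \eqref{eq:choice}, we have $\eta a+(j-b)A\geq\varepsilon A$ for a fixed $\varepsilon>0$. Hence $E\langle-q\varepsilon AK\rangle$ is nef on $\Gamma$. For large $A$, the bundle $E^\vee\otimes\omega_{X_0}$ has no section on the general $\Gamma$, and so none on $X_0$. Serre duality gives $H^2(X_0,E)=0$. Consequently $h^0(\cE)\geq\chi(\cE)$.

\emph{The Euler characteristic.} Put $u=c_1(\O(1))+K/3$ and $\nu=\sigma-1/3$, and let $v$ be the difference of the Chern roots of $Q$. From $c(Q)=c(V)/c(\O(-1))$ we get
\[
c_1(Q)=u+\tfrac23K,\qquad v^2\equiv-3u^2-4\nu K^2 .
\]
Together with $c_3(Q)=0$, this gives the following intersection numbers on $Y$, in units of $c_1^2$:
\begin{gather*}
u^2K^2=1,\qquad u^3K=0,\qquad u^4=-\nu,\\
v^2K^2=-3,\qquad uv^2K=0,\qquad u^2v^2=-\nu,\qquad v^4=15\nu .
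\end{gather*}
The Chern roots of $\cE_{j,r}$ are $qA(wu+tv+mK)$, where $m=(2-3b-j)/3$ and $t$ runs from $-r$ to $r$ in steps of $1/A$. We have
\[
\int_{-r}^r(wu+tv+mK)^4\,dt=2r(w^2-r^2)\bigl(6m^2-\nu(w^2+3r^2)\bigr)\,c_1^2 .
\]
Summing the Riemann--Roch formula over $j$ and $r$ yields $\chi(\cE)=c\,I(J,b,\sigma)A^7+O(A^6)$ with $c>0$. This is positive for large $A$.
\end{proof}

\section{A vanishing theorem with multiplicities}\label{se:vanishing}

\subsection{Models}\label{sse:models}
We return to a complex pair $(X,D)$ and fix the following data:
\begin{itemize}
\item a line bundle $M$, and a finite atlas of charts on which $K$, $M$ and some ample line bundle are trivial;
\item a section $h$ of a power of that ample bundle, with divisor $H$, such that $X^\circ=X\setminus H$ is disjoint from $D$, is contained in all the charts, and has \'etale coordinates $x,y$;
\item a smooth irreducible affine locally closed subvariety $Z$ of $X^\circ\times\A^2$, of dimension $n\in\{3,4\}$.
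\end{itemize}
We regard $X^\circ\times\A^2$ as a space of $2$-jets of curves, with coordinates $x,y,y',y''$. We assume that the first $n$ of these are \'etale coordinates on $Z$, and denote them by $z_1,\dots,z_n$. Complete them to generators $g_1,\dots,g_N$ of $\O(Z)$.

Spread out these data over a finitely generated subring $\Lambda\subset\C$. A homomorphism $\Lambda\to W$ gives models $\cX$ and $\cZ$ over $W$, with special fibres $X_0$ and $Z_0$. \emph{The letter $c$ will denote positive constants depending only on the data over $\Lambda$, and in particular not on $p$.}

We shall use Eisenstein's estimate for Taylor expansions. On an affine $\Lambda$-scheme with \'etale coordinates $z$ and generators $g_k$, the coefficient of $\epsilon^\beta$ in $g_k(z+\epsilon)$, for $\beta\neq0$, is a polynomial of degree at most $c(2|\beta|-1)$ in the generators. Indeed, the increments of the $g_k$ are equal to fixed polynomials in the generators, the $\epsilon_i$ and the increments themselves, in which every monomial contains an $\epsilon_i$ or two increments. The estimate follows by induction on $|\beta|$.

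Apply it to the formal substitution
\[
\Phi_u(x,y)=\bigl(x+ua_0,\ y+u(a_1+a_2x+a_3x^2)\bigr)
\]
on $X^\circ$, where $a_0,\dots,a_3$ are indeterminates. For a fixed function on $X^\circ$, the coefficient of $u^k$ in its pullback has poles of order $O(k)$ along $H$. After replacing $h$ by a power, we therefore have on each chart
\begin{equation}\label{eq:flow}
\Phi_u^*\,\O(\cU)\subset\O(\cU)[a][[u/h]],\qquad \Phi_u^*t_i\in t_i\bigl(1+(u/h)\,\O(\cU)[a][[u/h]]\bigr).
\end{equation}

\subsection{Degrees and orders}
The Greenberg transform $\cG$ of $\cZ$ represents the functor $R\mapsto\cZ(W_3(R))$. By \'etaleness, $\cG=Z_0\times\A^{2n}$. Its coordinates are the standard Witt components $z_{i,j}$ of the $z_i$, for $0\leq j\leq2$.

For an absolute value on $\kappa(\cG)$ that is trivial on $\kappa$, define its \emph{size} by
\[
\mathsf s=\max\bigl(1,\ |g_k|,\ |z_{i,j}|^{1/p^j}\bigr),
\]
where the $g_k$ are viewed as functions on $Z_0$. For $F\in\O(\cG)$, let $\deg F$ be the least $\Delta\geq0$ such that $|F|\leq\mathsf s^\Delta$ for all such absolute values.

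For $z\in\cG(\kappa)$, expand $F(z+\epsilon)$ as a power series in the components $\epsilon_{i,j}$. Here the sum is \emph{Witt vector addition} of coordinates. Let $\ord_zF$ be the order of this series, with $\epsilon_{i,j}$ of weight $p^j$. If $F\in\O(Z_0)$, this is the ordinary multiplicity. Since $[s](a_0,a_1,a_2)=(sa_0,s^pa_1,s^{p^2}a_2)$, it is in general the least order in $s$ of $F(z+[s]a)$ for $a\in W_3(\kappa)^n$. Both $\deg$ and $\ord$ extend to $\O(\cG)^{\pf}$ by homogeneity.

A point $z\in\cG(R)$, with $R$ perfect, defines an arithmetic jet $\phi_z$ by
\[
x\mapsto x(z)+\tau,\qquad y\mapsto y(z)+y'(z)\tau+\tfrac12y''(z)\tau^2 .
\]
Using the trivializations of $K$ and $M$ on one of the charts, a differential $P$ with values in $K^\alpha\otimes M^\beta$ gives a function $P_Z(z)=P(\phi_z)$ in $\O(\cG)^{\pf}$.

\begin{lemm}\label{lemm:degree}
If $P$ has degree at most $2A$ in each chart and $|\alpha|,|\beta|\leq A$, then $\deg P_Z\leq cA$.
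\end{lemm}

\begin{proof}
Embed the $\Lambda$-model of $Z$ in $\A^N\times\A^n$ by $(g,z)$, and let $\mathcal I$ be its ideal. By \'etaleness, there is a retraction of $V(\mathcal I^3)$ onto this model over $\A^n$. It is given by polynomials over $\Lambda$. Let $z\in\cG(R)$ lie over $z_0$, with $R$ perfect. The point $([g_k(z_0)],z_i)$ belongs to $V(\mathcal I^3)$, because $p^3=0$, and it retracts to $z$. Hence any fixed regular function on the model has norm at most $\mathsf s^c$ at the generic point $z$ of $\cG^{\pf}$.

Given an absolute value, work in a chart containing its centre on $X_0$. The coefficients of $P$ then have absolute value at most $1$. The functions $t_i^{\pm1}$, the first two total derivatives of $t_i$ with respect to $x$, and the transition functions of $K$ and $M$ are all regular on $Z$. Thus the digits of $\phi_z(\xi_i)$ are bounded by $\mathsf s^c$, and $|P_Z|\leq\mathsf s^{cA}$.
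\end{proof}

\subsection{Vanishing along curves}

\begin{prop}\label{prop:vanishing}
Let $\cC$ be a smooth projective curve of genus $g$ over $W$, with a divisor $\mathcal S$ \'etale over $W$, and put $\chi=2g-2+\deg\mathcal S$. Let $f\colon\cC\to\cX$ be a morphism with $f^{-1}\mathcal D\subset\mathcal S$ as sets. Assume that $x\circ f$ is \'etale on an open set $\cC^\circ$, and that the $2$-jet lift of $f$ maps $\cC^\circ$ into $\cZ$.

Let $P$ be a differential of weight $A$ with values in $L=K^\alpha\otimes M^\beta$. Then for every $w\in\cC^\circ(\kappa)$ there is a point $z\in\cG(\kappa)$, over the $2$-jet of $f$ at $w$, such that
\[
\ord_zP_Z\geq-\frac{A\chi+\deg f^*L}{5\deg f^*H}.
\]
\end{prop}

\begin{proof}
Fix $a_0,\dots,a_3\in W_3(\kappa[[s]])$. We evaluate $P$ on the deformation $\Phi_{[s]}\circ f$.

Let $\cC'$ be a small affine open set mapping to a chart $\cU$, with an \'etale coordinate $t$ that is a unit or an equation of $\mathcal S$. Let $\bar h$ be the reduction of $h\circ f$. Put
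\[
R=\O(\cC'_\kappa)[[s']],\qquad s=\bar h^5s',\qquad \mathcal R=W_3(R)[\tau]/(\tau^3).
\]
The rule $t\mapsto[\bar t]e^\tau$ defines a map $\O(\cC')\to\mathcal R$. The kernel of $\mathcal R\to R$ has fifth power zero, and it contains $h\circ f-[\bar h]$. So $h\circ f$ divides $[\bar h]^5$, and $[s]/(h\circ f)\in[s']\mathcal R$.

As $\mathcal R$ is $[s']$-adically complete, \eqref{eq:flow} shows that $\Phi_{[s]}\circ f$ defines a map $\O(\cU)\to\mathcal R$. This map sends each $t_i$ to a power of $[\bar t]$ times a unit $\gamma_i$. Setting $\xi_i\mapsto\log(\gamma_i/[\bar\gamma_i])$, we obtain an arithmetic jet over $R^{\pf}$. The value of $P$ on it is a series
\[
\sum_kP_ks^k,\qquad k\in\Z[1/p]_{\geq0},
\]
whose exponents have bounded denominators and in which each $\bar h^{5k}P_k$ is regular.

Changing $t$ amounts to a reparametrization, whose factor $\psi'$ is a transition function of $\omega_{\cC}(\mathcal S)$. Hence the first nonzero coefficient $P_k$, if there is one, defines a global section $P_k\,(d\log t)^A$ of
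\[
\omega_\cC(\mathcal S)^A\otimes f^*L(5kH)
\]
on the perfection of $\cC_\kappa$. This forces $A\chi+\deg f^*L+5k\deg f^*H\geq0$.

Now specialize at $w$, where $\bar h\neq0$. Let $z$ be the $2$-jet of $f$ at the $W_3(\kappa)$-point $t=[t(w)]$. Consider a point $z'=z+[s]a'$ with $a'\in W_3(\kappa)^n$. The values of $x,y,y',y''$ at $z'$ and at $z$ differ by multiples of $[s]$. We can therefore choose $a_0,\dots,a_3$ so that $\Phi_{[s]}$ carries $z$ to $z'$. The arithmetic jet constructed above is then a reparametrization of $\phi_{z'}$. So the order of $P_Z(z')$ in $s$ satisfies the stated bound.
\end{proof}

\section{A zero estimate}\label{se:zero}

We keep the notation of Section~\ref{se:vanishing}. The aim is to remove the variables $z_{i,1},z_{i,2}$ from a function while retaining its high vanishing. What makes this possible is the carry in Witt addition.

\subsection{Derivatives}
Fix $y=z_{i,j}$ with $j\geq1$, and put $t=z_{i,j-1}$. Let $F\in\O(\cG)$ involve no variable $z_{\bullet,k}$ with $k>j$. Define $\mathsf D_aF$ to be the coefficient of $\epsilon^a$ after adding to $z_i$ the Witt vector whose only nonzero component is $\epsilon$, in position $j-1$. This translation acts by
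\[
t\mapsto t+\epsilon,\qquad y\mapsto y-t^{p-1}\epsilon+O(\epsilon^2).
\]
We have
\begin{equation}\label{eq:D}
\ord_z\mathsf D_aF\geq\ord_zF-ap^{j-1},\qquad \deg\mathsf D_aF\leq\deg F+c\,ap^{j-1}.
\end{equation}
The first inequality holds because Witt addition is isobaric. For the second, extend an absolute value of size $\mathsf s$ by the Gauss norm with $|\epsilon|=\mathsf s^{-cp^{j-1}}$. By isobaricity and Eisenstein's estimate, its pullback under the translation has size at most $\mathsf s$. For the same reason, the Hasse derivative $\partial^{[\beta]}$ on $Z_0$ raises degrees by at most $c|\beta|$.

\begin{lemm}\label{lemm:coprime}
Suppose that $F$ has degree $r\geq1$ in $y$. Then $\mathsf D_0F,\dots,\mathsf D_rF$ have no common factor in $\mathbb L[y]$, where $\mathbb L$ is the field generated by $\O(Z_0)$ and the other variables $z_{\bullet,k}$ with $k\leq j$.
\end{lemm}

\begin{proof}
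Let $G\in\mathbb L[y]$ be monic and irreducible of degree $d$. We claim that $\mathsf D_aG\neq0$ for some $a$ with $1\leq a\leq d$.

For a power $q$ of $p$, let $\mathbb L_q$ be the subfield of $\mathbb L$ killed by $\mathsf D_1,\dots,\mathsf D_{q-1}$. On this field, $\partial=\mathsf D_q$ is a derivation with $\partial t^q=1$, $\partial^p=0$ and kernel $\mathbb L_{pq}$. Take $q$ maximal with $G\in\mathbb L_q[y^q]$, so that $q\leq d$. On this ring, $\mathsf D_q$ is the derivation
\[
\partial-(t^q)^{p-1}\,\partial/\partial(y^q).
\]
By Jacobson's formula, its $p$-th power is $\partial/\partial(y^q)$. If $\mathsf D_qG$ were zero, both $\partial/\partial(y^q)$ and $\partial$ would kill $G$, contradicting the maximality of $q$. This proves the claim.

For $a\geq1$, the polynomial $\mathsf D_aG$ has degree less than $d$. So the translate of $G$ has order at most $d$ in $\epsilon$ modulo $G$. If $G^e$ exactly divides $F$, the translate of $F$ has order at most $ed\leq r$ modulo $G$.
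\end{proof}

\subsection{Elimination}

\begin{prop}\label{prop:zero}
For every $\theta\in(0,1]$ there are integers $N_0,p_0$, depending only on $\theta$ and on the data over $\Lambda$, with the following property. Let $p\geq p_0$, $\Delta>0$ and $\Sigma\subset\cG(\kappa)$. Suppose that some nonzero $F\in\O(\cG)^{\pf}$ satisfies
\[
\deg F\leq\Delta,\qquad \ord_zF\geq\theta\Delta\quad\text{for all }z\in\Sigma.
\]
Then some nonzero element of $\O(Z_0)$ of degree at most $N_0$ vanishes on the image of $\Sigma$.
\end{prop}

\begin{proof}
After taking a power, we may assume that $F\in\O(\cG)$. We eliminate the $z_{i,2}$, and then the $z_{i,1}$, one at a time. Let $y=z_{i,j}$ be the current variable and $r$ the degree of $F$ in $y$. If $r=0$ there is nothing to do.

An absolute value that is trivial on $\kappa(Z_0)$ and the other variables shows that $rp^j\leq\Delta$. Gauss extensions with $|y|=1$ show that the coefficients of a polynomial in $y$ have no larger degree than the polynomial itself. By Lemma~\ref{lemm:coprime}, a general $\kappa$-linear combination $F'$ of $\mathsf D_0F,\dots,\mathsf D_rF$ is coprime to $F$. For large $p$, \eqref{eq:D} gives
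\[
\deg F'\leq\Delta+c\Delta/p\leq2\Delta,\qquad \ord_zF'\geq\theta\Delta-\Delta/p\geq\theta\Delta/2 .
\]
Let $G$ be the resultant of $F$ and $F'$, both regarded as of degree $r$ in $y$. It is nonzero, it involves neither $y$ nor the variables already eliminated, and $\deg G\leq3r\Delta$.

In the expansion at $z\in\Sigma$, the function $y$ is $\epsilon_{i,j}$ plus a series in the other variables, and the remaining coordinates do not involve $\epsilon_{i,j}$. As resultants are invariant under translation, $G$ is also the resultant with respect to $\epsilon_{i,j}$. For $a\leq\theta r/4$, the coefficients of $\epsilon_{i,j}^a$ in $F$ and $F'$ have order at least $\theta\Delta/2-ap^j\geq\theta\Delta/4$. So at least $\theta r/4$ columns of the Sylvester matrix have all their entries of order at least $\theta\Delta/4$. Therefore
\[
\ord_zG\geq\frac{\theta^2}{48}\cdot3r\Delta .
\]
We continue with $(G,\,3r\Delta,\,\theta^2/48)$ in place of $(F,\Delta,\theta)$.

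After $2n$ steps we have a nonzero $G\in\O(Z_0)$ and $\Delta'>0$ such that $\deg G\leq\Delta'$, and $G$ has multiplicity at least $\theta'\Delta'$ on the image of $\Sigma$. Here $\theta'>0$ depends only on $\theta$. Take a large power $q$ of $p$ and an integer $l$ with $nq\leq l\theta'\Delta'\leq2nq$. Since the $z_i$ are \'etale coordinates, we can write uniquely
\[
G^l=\sum_{0\leq\beta_i<q}G_\beta^q\,z^\beta,\qquad G_\beta\in\O(Z_0).
\]
At each point under consideration, $G^l$ lies in the ideal generated by the $q$-th powers of elements of the maximal ideal. So all the $G_\beta$ vanish there. Finally, with $\mathbf q=(q-1,\dots,q-1)$, we have $G_\beta^q=\partial^{[\mathbf q]}(G^lz^{\mathbf q-\beta})$. Hence $\deg G_\beta\leq2n/\theta'+c$, and any nonzero $G_\beta$ has the required properties.
\end{proof}

\section{Proofs of the main results}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem~\ref{theo:A}]
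Take $\delta$ as in \eqref{eq:choice}. Suppose that there are infinitely many distinct curves $C_i\not\subset D$ with
\begin{equation}\label{eq:bad}
\chi_i<\tfrac38d_i,\qquad\text{where }\chi_i=\chi(C_i),\quad d_i=K\cdot C_i .
\end{equation}
Lift them to the logarithmic Demailly--Semple tower $X_2\to X_1\to X$ of \cite{Dem,DL}. After passing to a subsequence, there is an irreducible closed set $Z'\subset X_2$ which is the Zariski closure of every infinite subfamily of the lifts. It dominates $X$.

\emph{Step 1: $Z'$ dominates $X_1$.} Otherwise its image in $X_1$ is a surface, carrying a foliation with infinitely many invariant algebraic curves. By Jouanolou's theorem \cite{Jou}, this foliation has a rational first integral. We get a generically finite morphism $X'\to X$ from a smooth fibred surface, such that almost all the $C_i$ are birational images of general fibres $C_i'$. We may assume that the reduced preimage $D'$ of $D$ has normal crossings. Adjunction and the logarithmic ramification formula then give
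\[
\chi_i=(K_{X'}+D')\cdot C_i'\geq d_i,
\]
contrary to \eqref{eq:bad}.

\emph{Step 2: the equation of $Z'$.} Suppose that $Z'\neq X_2$. Then $Z'$ defines a prime divisor in $J_2$, invariant under reparametrization. It is the zero divisor of an invariant $2$-jet differential $R$ of some weight $m\geq1$, with values in a line bundle $M$ on $X$. Locally, $R$ is a polynomial in the first derivatives and the Wronskian. Its leading coefficient with respect to the Wronskian is a nonzero section of
\[
S^{m-3k}\Omega\otimes K^k\otimes M
\]
for some $0\leq k\leq m/3$ (see \cite{Dem,DEG,DL}). By Step 1, this section has nonzero pullback to almost all the $C_i$. Hence $(m-3k)\chi_i+kd_i+M\cdot C_i\geq0$, and so
\begin{equation}\label{eq:R}
m\chi_i+M\cdot C_i\geq-m\max(0,\ d_i/3-\chi_i).
\end{equation}
If $Z'=X_2$, we put $R=1$, $m=0$ and $M=\O_X$, and take $e=0$ below.

Choose data as in Section~\ref{sse:models}, with this $M$ and with $Z$ a dense open subset of $Z'$. This is possible by Step 1. Discard the finitely many curves whose lifts miss $Z$ or for which \eqref{eq:R} fails.

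\emph{Step 3: an auxiliary function.} Since $K$ is ample, $\Omega$ is semistable with respect to $K$ \cite{Gue}. By \cite{MR}, it remains semistable on a general curve $\Gamma$ in a large multiple of $K$. As $\eta<1/2$, the twist $\Omega\langle-\eta K\rangle$ is ample on $\Gamma$ \cite[\S6.4]{Laz}. Ampleness is an open condition. After enlarging $\Lambda$, Proposition~\ref{prop:existence} therefore applies to every model over $W$. We may also assume that the divisor of $R$ stays prime, or empty, in every geometric fibre.

For such a model, let $P$ be the differential of weight $A$ given by that proposition. Divide it by the largest possible power of $R$, writing $P=R^eP'$ with $e\in\Z[1/p]_{\geq0}$. Then $P'$ has weight $A'=A-em\geq0$, has degree at most $2A$, and takes values in $L=K^{-bA}\otimes M^{-e}$.

We claim that $P'_Z\neq0$. By construction, $P'$ does not vanish at a general arithmetic jet whose reduction modulo $p$ lies over $Z_0$. After reparametrization, such a jet has the form
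\[
x\mapsto[x_0]+\tau,\qquad y\mapsto v_0+v_1\tau+\tfrac12v_2\tau^2,
\]
with $v_k\in W_{3-k}(\kappa)$. It equals $\phi_z$ for some $z\in\cG(\kappa)$, because $(x,y,y')\colon\cZ\to\A^3$ is smooth. This proves the claim.

By \eqref{eq:R}, \eqref{eq:bad} and $em\leq A$, we have
\[
A'\chi_i+L\cdot C_i\leq A\bigl(\max(\chi_i,\,d_i/3)-bd_i\bigr)\leq-A\bigl(b-\tfrac38\bigr)d_i .
\]
Also $H\cdot C_i\leq c\,d_i$, since $K$ is ample. Lemma~\ref{lemm:degree} gives $\deg P'_Z\leq\Delta$, with $\Delta$ a constant multiple of $A$. At every point supplied by Proposition~\ref{prop:vanishing} on a model of one of the $C_i$, we thus have
\begin{equation}\label{eq:order}
\ord_zP'_Z\geq\theta\Delta .
\end{equation}
Here $\theta\in(0,1]$ depends neither on $i$ nor on the homomorphism $\Lambda\to W$.

\emph{Step 4: the contradiction.} Let $N_0,p_0$ be given by Proposition~\ref{prop:zero} for this $\theta$. Let $\bar Z$ be the normalization of the projective closure of $Z\subset\A^N$, and let $H_\infty$ be the pullback of the hyperplane at infinity. The lifts of the $C_i$ are Zariski dense in $Z$. We can therefore choose finitely many points on the normalizations of the $C_i$, at which $x$ is \'etale, whose $2$-jets form a set $\Sigma_0\subset Z$ on which no nonzero element of $H^0(\bar Z,N_0H_\infty)$ vanishes.

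Spread out these points and the finitely many curves carrying them over a finitely generated ring $\Lambda'\supset\Lambda$. After localization, $\Lambda'$ is smooth over $\Z$ and the curves satisfy the hypotheses of Proposition~\ref{prop:vanishing}. We may also assume that the geometric fibres of $\bar Z$ are normal and that, by semicontinuity, the above property of $\Sigma_0$ holds in each of them.

Choose a $\kappa$-point of $\operatorname{Spec}\Lambda'$ with $p\geq p_0$ odd, and lift it to $W$. By \eqref{eq:order} and Proposition~\ref{prop:zero}, a nonzero function of degree at most $N_0$ on $Z_0$ vanishes on the reduction of $\Sigma_0$. By the definition of the degree, this function is a section of $N_0H_\infty$. This contradicts the choice of $\Sigma_0$.
\end{proof}

\subsection{The unit equation}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Let $X\subset\P^3$ be the plane \eqref{eq:unit}, and let $D$ be the union of its four coordinate lines. Then $K=\O(1)$, and $c_2$ is the topological Euler characteristic of $X\setminus D$, which is $1$. Let $F$ be a nonzero form vanishing on the finitely many exceptions to Theorem~\ref{theo:A}.

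A solution with $F(u_1,u_2,u_3)\neq0$ defines a map, of some degree $e$, from $B$ onto a non-exceptional curve $C\not\subset D$. The preimage of $D$ is contained in $S$. The height of the solution is $e\,K\cdot C$, and the Riemann--Hurwitz formula gives $2g-2+|S|\geq e\,\chi(C)$.
\end{proof}

\begin{exem}\label{exem:hecke}
The following variant of the construction in \cite{ACG} shows that $8/3$ cannot be replaced by a constant less than $2$. Let $\lambda$ be the modular lambda function and $\ell$ an odd prime. Consider the modular curve of $\Gamma(2)\cap\Gamma_0(\ell)$, with $S$ its set of cusps, so that $2g-2+|S|=\ell+1$. The $S$-units
\[
\lambda(\tau),\qquad 1-\lambda(\tau),\qquad -\lambda(\ell\tau),\qquad \lambda(\ell\tau)-1
\]
satisfy \eqref{eq:unit}. The pair $(\lambda(\tau),\lambda(\ell\tau))$ has poles at two cusps, of orders $(1,\ell)$ and $(\ell,1)$. The height is therefore $2\ell$. As $\ell$ varies, these solutions give infinitely many plane curves, and the ratio $2\ell/(\ell+1)$ tends to $2$.
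\end{exem}

\end{document}
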